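# The Plateau problem for Gaussian curvature in complete Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract:** Spruck's conjecture on locally strictly convex hypersurfaces of prescribed Gaussian curvature and boundary holds in every complete Riemannian 3-manifold, and has counterexamples in every higher dimension. In all dimensions it holds in round spheres and in manifolds carrying a strictly convex function. In particular, no stability, rigidity or genericity hypothesis is needed in Hadamard manifolds.

## 1 - Introduction.

Throughout, $M$ is a complete Riemannian manifold of dimension $n+1\geq3$, $\phi$ is a smooth positive function on $M$, and $S$ is a compact, connected $n$-manifold with non-empty boundary. Unless stated otherwise, immersions are smooth up to the boundary. An immersion $X:S\to M$ is **locally strictly convex** (LSC) when it has a unit normal $N$, called outward, whose shape operator $A=\nabla N$ is positive definite. Its **Gaussian curvature** is $K=\det A$. A **barrier** is an LSC immersion $\hat X$ with $K\geq\phi\circ\hat X$. A **solution** of the corresponding Plateau problem is an LSC immersion $X:S\to M$ such that
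$$X|_{\partial S}=\hat X|_{\partial S},\qquad K=\phi\circ X.$$

Spruck [23] conjectured that, for constant $\phi$ in $\mathbb R^{n+1}$, a barrier guarantees a solution. Guan & Spruck [6] and Trudinger & Wang [25] proved this. Labourie [13] treated surfaces in negatively curved Hadamard manifolds. In Hadamard manifolds of any dimension, Smith [19, Theorem 1.1] solved the problem for graphs over a convex hypersurface, assuming the data to be stable and rigid.

The strongest later results that we know in variable curvature are also due to Smith. By [20] and [22], solutions exist in Hadamard manifolds when the barrier has $K>\phi$ and its boundary is *generic*, meaning that distinct sheets of the boundary are never tangent. For $n\geq3$, he remarks in [20] that approximation is not expected to remove the latter condition. For $n=2$, he obtains in [21] solutions in complete manifolds of non-positive curvature, smooth in the interior and Lipschitz up to the boundary.

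Let $R_0$ be the greatest distance from a point of $S$ to $\partial S$ in the metric induced by $\hat X$, and let $\Omega\subseteq M$ be the closed $R_0$-neighbourhood of $\hat X(\partial S)$. A smooth function is **strictly convex** when its Hessian is positive definite.

**Theorem 1.1.** *Let $\hat X$ be a barrier. Suppose that either*

*(i) some neighbourhood of $\Omega$ carries a strictly convex function; or*

*(ii) $M$ has constant positive curvature.*

*Then there is a solution. It is reached from $\hat X$ by a deformation through LSC immersions which fixes the boundary and never moves outwards.*

*Remark:* Condition (i) always holds in Hadamard manifolds and, by [4], in non-compact manifolds of positive sectional curvature. The boundary may meet itself in any way.

Now let $M$ be a Hadamard manifold. Let $\Sigma_0$ be a compact, connected, immersed hypersurface with non-empty boundary, unit normal $N_0$ and shape operator $A_0\geq0$. The **graph** of a function $u\geq0$ on $\Sigma_0$ is $\exp(uN_0)$, with normal pointing away from $\Sigma_0$.

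We express the Alexandrov bounds of [19] as follows. A Lipschitz function $\hat u\geq0$ vanishing on $\partial\Sigma_0$ is a **weak barrier** for $k>0$ if there is $\epsilon>0$ with this property: at every point of $\Sigma_0$, $\hat u$ is touched locally from above by a smooth function whose graph has $A\geq\epsilon\,\mathrm{Id}$ and $K\geq k+\epsilon$ there. Stability and rigidity may then be deleted from [19, Theorem 1.1]:

**Theorem 1.2.** *If $\det A_0\leq k$ and $\hat u$ is a weak barrier for $k$, then there is a smooth function $u$, with $0\leq u\leq\hat u$, whose graph is LSC with $K=k$.*

Whether any hypothesis on $M$ is needed depends on the dimension.

**Theorem 1.3.** *If $n=2$, then every barrier in every complete $M$ admits a solution.*

**Theorem 1.4.** *For every $n\geq3$ there are a complete $M^{n+1}$, a compact, embedded LSC hypersurface $\hat\Sigma\subseteq M$ with $K>1$, and $k_0>0$, such that $\partial\hat\Sigma$ bounds no compact, immersed LSC hypersurface with $K<k_0$, of any topological type.*

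*Remark:* The obstruction comes from a closed geodesic. For $n\geq3$ we do not characterise the manifolds in which the conjecture holds. In particular, we do not know whether it suffices that every geodesic leave every compact set.

Existence is proved by moving the barrier inwards with the speed $f$ defined by $\det(A-f\,\mathrm{Id})=\phi$. This is a geometric form of a parabolic Monge-Ampère equation of Krylov [10]. Flows have been used before to prescribe the Gaussian curvature of graphs, for example in [17]. The two main new ingredients are a uniform collar along an arbitrary immersed boundary, and a bound for the largest principal curvature in terms of the speed. Together they show that the flow exists for all time in every complete manifold.

The argument is arranged as follows:

(a) Section 2 introduces the flow;

(b) Sections 3 and 4 construct the collar and bound the speed there;

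(c) Sections 5, 6 and 7 bound the curvature;

(d) Sections 8, 9 and 10 prove Theorems 1.1, 1.3 and 1.4 respectively; and

(e) Appendix A smooths weak barriers, completing the proof of Theorem 1.2.

## 2 - The Flow.

For $x\in M$ and any self-adjoint $A$, let $f=f(A,x)$ be the unique number such that
$$B:=A-f\,\mathrm{Id}>0,\qquad\det B=\phi(x).$$
The function $f$ is smooth, and is elliptic and concave in $A$. An immersion is a barrier exactly when $f\geq0$, and is LSC with $K=\phi$ exactly when $f=0$. We assume that $\hat X$ is not already a solution, and first adjust it so that $f$ vanishes along the boundary.

**Lemma 2.1.** *There are barriers $X_0$, arbitrarily $C^1$-close to $\hat X$, with $X_0=\hat X$ and $K=\phi$ along $\partial S$. They are reached from $\hat X$ by inward deformations through LSC immersions.*

**Proof:** Take a Morse function $\rho$ which is positive in the interior and vanishes on $\partial S$, with $d\rho\neq0$ there. After a diffeomorphism of $S$, its critical points lie in the non-empty open set $\{K>\phi\}$. Push $\hat X$ inwards by $s(e^{\alpha\rho}-1)$. The first variation of $\log(K/\phi)$ is
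$$e^{\alpha\rho}\big(\alpha^2\langle A^{-1}\nabla\rho,\nabla\rho\rangle+O(\alpha)\big).$$
For large $\alpha$ this is positive on $\{K=\phi\}$. For small $s>0$ we thus obtain $K>\phi$ everywhere.

On the new hypersurface, let $d$ be the distance to the boundary and let $\nu=\nabla d$. Near $\partial S$, define $a>0$ by $\det(A-a\,\nu\otimes\nu)=\phi$. Choose $\chi\in C_c^\infty([0,\infty))$ with
$$\chi(0)=\chi'(0)=0,\qquad\chi''(0)=-1,\qquad\chi''(r)\geq-1+\min(r,1/2).$$
Pushing inwards by $\epsilon^2a\chi(d/\epsilon)$ changes the shape operator to
$$A+a\chi''(d/\epsilon)\,\nu\otimes\nu+O(\min(d,\epsilon)).$$
For small $\epsilon$, this is positive definite and $K-\phi\geq c\min(d/\epsilon,1/2)-C\min(d,\epsilon)\geq0$. Moreover, $K=\phi$ on $\partial S$. This defines $X_0$.

For $\epsilon\ll s\ll1$, $X_0$ is the inward normal graph over $\hat X$ of a non-negative function which is small in $C^1$ and bounded in $C^2$. Multiplying this function by $\theta\in[0,1]$ interpolates, up to a small error, between two uniformly positive shape operators. This gives the deformation. $\square$

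Consider the flow
$$\partial_tX=-fN,\qquad X(\cdot,0)=X_0,\qquad X=\hat X\ \text{on }\partial S.$$
For normal graphs over $X_0$, this is a parabolic Dirichlet problem satisfying the first compatibility condition. It has a short-time $C^{2+\alpha,1+\alpha/2}$ solution, smooth for $t>0$ (see [15]). The maximum principle, applied to the time derivative, gives $f\geq0$. After shifting time slightly, we have a smooth flow of barriers on a maximal interval $[0,T)$, with $f=0$ on $\partial S$.

Let $g$ be the induced metric and let $W=R^M(\cdot,N)N$. The usual variation formulae are
$$\partial_tg=-2f\langle A\cdot,\cdot\rangle,\qquad\nabla_tN=\nabla f,\qquad\partial_tA=\nabla^2f+fA^2+fW.\tag{2.1}$$
Since $g$ decreases, the flow stays in a fixed compact neighbourhood of $\Omega$, which may be taken as small as we wish. Unless stated otherwise, positive constants $C,c$ and the constants in $O(\cdot)$ are independent of $t$ and $T$.

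Let $\lambda_1\geq\dots\geq\lambda_n$ be the principal curvatures, with orthonormal principal directions $e_i$. Set
$$\mu_i=\lambda_i-f,\qquad E=n\Big(\sum\mu_j^{-1}\Big)^{-1},\qquad\omega_i=\frac E{n\mu_i},\qquad Q=\sum\omega_i\lambda_i^2.$$
Then $\lambda_1\geq c$, $0\leq f\leq\lambda_n$, $E\leq\min(\phi^{1/n},n\mu_n)$, and
$$\sum\omega_i=1,\qquad\sum\omega_i\lambda_i=f+E,\qquad f^2\leq Q\leq f^2+2fE+E\lambda_1.\tag{2.2}$$
Semicolons denote covariant derivatives along the hypersurface, and $\operatorname{Hess}$ is the ambient Hessian. Write
$$\Delta F=\sum\omega_iF_{;ii},\qquad\mathcal P=\partial_t-\Delta,\qquad|\nabla F|_\omega^2=\sum\omega_iF_{;i}^2.$$
A **parabolic maximum** of $F$ is an interior point, with $t>0$, at which $F$ is maximal among nearby points of no later time. At such a point, $\nabla F=0$ and $\mathcal PF\geq0$.

**Proposition 2.2.** *Let $w$ be a function and $Y$ a vector field, defined locally on $M$, and let $\sigma=\langle Y,N\rangle$. Then:*

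*(i) $\mathcal Pf=f\big(Q+\sum\omega_iW_{ii}+O(E)\big)$;*

*(ii) $\mathcal Pw=E\,dw(N)-\sum\omega_i\operatorname{Hess}w(e_i,e_i)$; and*

*(iii) $\mathcal P\sigma=Q\sigma+O(1+f)$ and $|\nabla\sigma|_\omega=O(1+\sqrt Q)$, with constants depending on $\|Y\|_{C^2}$.*

**Proof:** Differentiating $\log\det B=\log\phi$ in space or time gives
$$\sum\omega_i\,\partial A_{ii}=\partial f+\tfrac En\,\partial\log\phi.\tag{2.3}$$
With (2.1), this yields (i). Assertion (ii) follows from (2.2) and $w_{;ii}=\operatorname{Hess}w(e_i,e_i)-\lambda_i\,dw(N)$. Finally, $\partial_t\sigma=\langle Y,\nabla f\rangle+O(f)$ and $\sigma_{;i}=O(1+\lambda_i)$, while the Codazzi equation gives
$$\sigma_{;ii}=\sum_k\langle Y,e_k\rangle A_{ii;k}-\lambda_i^2\sigma+O(1+\lambda_i).$$
Assertion (iii) now follows from (2.2) and (2.3). $\square$

## 3 - First Order Control Near the Boundary.

Let $\Phi$ be the normal exponential map of $\hat X|_{\partial S}$. We work near the zero section of the normal bundle, with the pulled-back metric. Self-intersections of the boundary therefore play no role.

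Let $N_0$ and $\nu_0$ be the outward normal and inward conormal at $t=0$. For small $\delta>0$, take functions $v,z$ which vanish on the zero section and satisfy there
$$\nabla v=-N_0+\delta\nu_0,\qquad\nabla z=N_0-2\delta\nu_0.$$
Their Hessians restrict on $T\partial S$ to $-A+O(\delta)$ and $A+O(\delta)$. After adding suitable multiples of the squared distance to the zero section, $v$ is strictly concave and $z$ is strictly convex nearby. With the projection $y$ onto $\partial S$, they give coordinates $(y,v,z)$.

**Proposition 3.1.** *There are $h>0$ and smooth maps $e,u$ from $\partial S\times[0,h]\times[0,T)$ into $S$ and $\mathbb R$ such that:*

*(i) $X(e(y,v,t),t)=\Phi(y,v,u(y,v,t))$;*

*(ii) $(e,u)=(y,0)$ when $v=0$, and $e\notin\partial S$ when $v>0$;*

*(iii) $N=\nabla G/|\nabla G|$, where $G=u-z$; and*

*(iv) $-3v\leq u\leq0$, and $|Du|\leq C$ for $v\leq h/2$.*

**Proof:** Let $D$ be the product connection on $\partial S\times[0,h]$, and write $\hat\xi=(\xi,du(\xi))$. As long as (i) and (iii) hold, $u_t=|\nabla G|f\geq0$ and
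$$|\nabla G|A(\hat\xi,\hat\xi)=D^2u(\xi,\xi)+\big(u_v\operatorname{Hess}v+\langle D_yu,\nabla dy\rangle-\operatorname{Hess}z\big)(\hat\xi,\hat\xi).\tag{3.1}$$
Write $u_v^-=\max(-u_v,0)$. The choice of $v$ and $z$ gives, for $\xi\neq0$,
$$D^2u(\xi,\xi)>-C\,(u_v^-+|D_yu|)\,\big(|\xi|^2+du(\xi)^2\big).\tag{3.2}$$
The constants in this proof do not depend on $h$.

For small $h$, the maps exist at $t=0$, with $-3\leq u_v\leq-1$ and $|D_yu|\leq1/2$, because $u_v=-2$ along the boundary. As long as $\partial_z$ is transverse to the hypersurface, the implicit function theorem continues the solution $(e,u)$ of (i) uniquely in $t$. To apply it, extend $X$ slightly beyond $\partial S$. If $e(y,v,t)$ ever lay in $\partial S$, it would be constant in $t$, by uniqueness and because the boundary is fixed. Hence (ii) persists, and $e$ never leaves $S$.

Let $t_1>0$ be the supremum of the times up to which the continuation exists and satisfies
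$$|u|\leq4h,\qquad|D_yu|\leq1,\qquad u_v\geq-4.$$
For small $h$, we improve these bounds on $[0,t_1)$.

First, $u\geq-3v$ by monotonicity in $t$, so that $u_v\geq-3$ at $v=0$. By (3.2), $u_{vv}\geq-C$ wherever $u_v\leq0$. Thus $u_v\geq-3-Ch$.

Next, at a positive maximum of $u(\cdot,t)$, we would have $D_yu=0$, $u_v\geq0$ and $D^2u\leq0$ on $T\partial S$. Since $n\geq2$, this contradicts (3.2). Thus $u\leq0$.

Finally, (3.2) gives $D_y^2u\geq-C$. Since $|u|\leq3h$, following a geodesic of $\partial S$ for length $\sqrt h$ gives $|D_yu|\leq C\sqrt h$.

Consequently, if $t_1<T$, transversality must degenerate. There are then points $(y_j,v_j,t_j)$, with $t_j\to t_1$, at which $u_v\to+\infty$. Pass to a subsequence along which $y_j$, $v_j$, $u$ and $e$ converge, and let $q\in S$ be the limit of $e$. Using a local inverse of $\Phi$, regard $v$ as a function near $(q,t_1)$.

At $(q,t_1)$ we have $N=\nabla v/|\nabla v|$. The restriction of $v$ to the hypersurface therefore has a critical point with Hessian $\operatorname{Hess}v-|\nabla v|A<0$. It has a strict maximum at $q$ over some small closed ball $D_0\subseteq S$. On the other hand, move $y$ a fixed distance from $y_j$ along a path in $\partial S$. The point $e(y,v_j,t_j)$ must leave $D_0$, and $v=v_j$ until it does so. In the limit, the maximum is also attained on the frontier of $D_0$, a contradiction. Hence $t_1=T$.

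It remains to bound $u_v$ from above. By (3.2), $(\arctan u_v)_v\geq-C$ wherever $u_v\geq0$. If $u_v\geq8$ at a point with $v\leq h/2$, then, for small $h$, $u_v\geq7$ from there to $v=h$. This forces $u>0$ at $v=h$, which is impossible. $\square$

Denote by $\mathcal C_r$ the collar $\{v\leq r\}$. At each time, $e$ is a local diffeomorphism, so local computations on $S$ apply on the collar. By path lifting, $e(\mathcal C_r)$ contains every point within distance $cr$ of $\partial S$.

## 4 - Interlude - Local Bounds for the Speed.

We localise the estimate of Tso [26]. This is possible because $\sum\omega_i=1$.

**Lemma 4.1.** *Let $\epsilon,\rho\in(0,1]$. Suppose that, near some point,*
$$\|Y\|_{C^2}\leq1/\epsilon,\quad\sigma=\langle Y,N\rangle\geq2\epsilon,\quad0<\zeta\leq1,\quad|\nabla\zeta|\leq1/\rho,\quad\mathcal P\zeta\leq1/\rho^2.$$
*If $\zeta f/(\sigma-\epsilon)$ has a positive parabolic maximum at this point, then $\zeta f\leq C(\epsilon)/\rho$ there.*

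**Proof:** Apply $\mathcal P$ to the logarithm, using $\mathcal P\log F=\mathcal PF/F+|\nabla\log F|_\omega^2$. Since $\nabla\log f=\nabla\log(\sigma-\epsilon)-\nabla\log\zeta$, the terms quadratic in $\nabla\sigma$ cancel. Proposition 2.2 and $f\leq\sqrt Q$ then give
$$\epsilon^2Q\leq\frac{\epsilon Q}{\sigma-\epsilon}\leq\frac{C\sqrt Q}{\rho\zeta}+\frac C{\rho^2\zeta^2}.$$
Thus $\zeta f\leq\zeta\sqrt Q\leq C/\rho$. $\square$

Taking $Y=-\partial_z$ and $\zeta=1-2v/h$ on $\mathcal C_{h/2}$, and recalling that $f=0$ on $\partial S$, we obtain:

**Corollary 4.2.** *$f\leq C$ on $\mathcal C_{h/4}$.*

## 5 - Curvature Bounds Along the Boundary.

The aim of this section is:

**Proposition 5.1.** *$\|A\|\leq C$ on $\partial S\times[0,T)$.*

We use the barrier method of Caffarelli, Nirenberg & Spruck [2] and Guan [5], together with Trudinger's treatment [24] of the double normal derivative.

Take coordinates $x=(y^1,\dots,y^{n-1},v)$ on $\mathcal C_{h/4}$, centred at any boundary point. By (3.1), the flow equation has the form
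$$\log\det b=\mathcal B(x,u,Du),\qquad b_{ij}=u_{ij}+\mathcal A_{ij}(x,u,Du)-u_t\,g_{ij}(x,u,Du),$$
where $b>0$, $g(\xi,\xi)=|\hat\xi|^2$ and
$$\mathcal A(\xi,\xi)=(u_k\operatorname{Hess}x^k-\operatorname{Hess}z)(\hat\xi,\hat\xi).$$
The quantities $u$, $Du$ and $u_t$ are bounded. Let $(b^{ij})$ be the inverse of $b$, let $\mathcal T=\sum b^{ii}\geq c$, and let $p$ denote the gradient variable. Define
$$\mathcal L=b^{ij}(g_{ij}\partial_t-\partial_i\partial_j)-\beta^k\partial_k,\qquad\beta^k=b^{ij}\partial_{p_k}(\mathcal A_{ij}-u_tg_{ij})-\partial_{p_k}\mathcal B.$$
Then $|\beta|\leq C\mathcal T$, and differentiating the equation gives $|\mathcal Lu_l|\leq C\mathcal T$.

**Lemma 5.2.** *Let $F=\pm u_l-\gamma(y)$, where $\|\gamma\|_{C^2}\leq C$. Suppose that $F\geq0$ on $\{v=0,\ t\leq t_0\}$ and that $F$ vanishes at $(0,t_0)$. Then $F_v(0,t_0)\geq-C'$.*

**Proof:** Since $\partial_{p_n}\hat\xi=\xi^n\partial_z$,
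$$\partial_{p_n}(\mathcal A-u_tg)(\xi,\xi)=\operatorname{Hess}v(\hat\xi,\hat\xi)+O(|\xi^n||\xi|)\leq-c|\xi|^2+C(\xi^n)^2.$$
Thus $\mathcal Lv\geq c\mathcal T-Cb^{nn}-C$. Let $\eta=v-\Lambda v^2$. For large $\Lambda$ and $v\leq1/(4\Lambda)$,
$$\mathcal L\eta\geq\tfrac c2\mathcal T+\Lambda b^{nn}-C\geq\tfrac c4\mathcal T,$$
because $\frac c4\mathcal T+\Lambda b^{nn}\geq n\big((c/4)^{n-1}\Lambda/\det b\big)^{1/n}$.

Fix a small $r\leq1/(4\Lambda)$, and consider $F+C_1|y|^2+C_2\eta$ on $\{|y|\leq r,\ v\leq r,\ t\leq t_0\}$. The function $F$ is bounded, and $F\geq-Cv$ at $t=0$. For $C_2\gg C_1\gg1$, the sum is therefore non-negative on the parabolic boundary and is a supersolution of $\mathcal L$. It is thus non-negative throughout. Differentiating at its zero $(0,t_0)$ gives the result. $\square$

**Proof of Proposition 5.1:** Along the boundary, $u_t=u_\alpha=u_{\alpha\beta}=0$ for $\alpha,\beta<n$. Lemma 5.2 with $F=\pm u_\alpha$ bounds $u_{\alpha n}$. Every entry of $b$ other than $b_{nn}$ is therefore bounded.

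For $\xi$ tangent to $\partial S$,
$$b(\xi,\xi)=u_v\operatorname{Hess}v(\xi,\xi)-\operatorname{Hess}z(\xi,\xi).$$
Fix $T'<T$, and let $m\in(0,C]$ be the minimum of this quantity over all unit $\xi\in T\partial S$ and all $t\leq T'$. Centre the coordinates at a minimising point, and extend $\xi$ to a unit field. Lemma 5.2 applies to
$$F=-u_v-\frac{m+\operatorname{Hess}z(\xi,\xi)}{-\operatorname{Hess}v(\xi,\xi)},$$
and gives $u_{nn}\leq C$ at that point. There $b$ is bounded and $\det b\geq c$, so that $m\geq c$, independently of $T'$.

The tangential block of $b$ is thus uniformly positive along the whole boundary. Since $\det b\leq C$, the entry $b_{nn}$ is bounded. $\square$

## 6 - Curvature Bounds Over the Interior.

We now control the curvature by the speed.

**Proposition 6.1.**

*(i) $\lambda_1\leq Ce^{Ct}(1+f)$ everywhere;*

*(ii) $\lambda_1\leq C$ on $\mathcal C_{h/4}$; and*

*(iii) under either hypothesis of Theorem 1.1, $\lambda_1\leq C(1+f)$ everywhere.*

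When $M$ has constant positive curvature, we rescale it at the outset to have curvature $1$. An inequality involving $\lambda_1$ holds **weakly** if, at each point, it holds for a smooth function touching $\lambda_1$ from below there. This suffices for the maximum principle.

**Lemma 6.2.** *Let $\gamma=\frac2{3(n-1)}$. Weakly,*
$$\mathcal P\log\lambda_1\leq Q-E\lambda_1+\mathcal E+C\lambda_1^{-2}|\nabla f|_\omega^2-\gamma|\nabla\log\lambda_1|_\omega^2,$$
*where $\mathcal E\leq C$. If $M$ has constant curvature $1$, then $\mathcal E\leq-1+2f/\lambda_1+CE$.*

**Proof:** As in [19, Section 6], extend $e_1$ by parallel transport along radial geodesics. Keep it constant in time, and put $a=A(e_1,e_1)/g(e_1,e_1)$. At the point in question, $a_{;i}=A_{11;i}$ and $a_{;ii}=A_{11;ii}$, while $\partial_ta=f_{;11}+f\lambda_1^2+fW_{11}$. Simons' identity reads
$$A_{11;ii}=A_{ii;11}+\lambda_1\lambda_i(\lambda_1-\lambda_i)+O(\lambda_1).$$
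In curvature $1$, its last term equals $\lambda_1-\lambda_i$. Differentiating $\log\det B=\log\phi$ twice gives
$$\sum\omega_iA_{ii;11}=f_{;11}+\frac En\sum_{i,j}\frac{B_{ij;1}^2}{\mu_i\mu_j}+O(E\lambda_1).$$
By (2.2), it follows that
$$\mathcal P\log a=Q-E\lambda_1+\mathcal E_0+\frac En\Big(\sum_i\frac{A_{11;i}^2}{\mu_i\lambda_1^2}-\frac1{\lambda_1}\sum_{i,j}\frac{B_{ij;1}^2}{\mu_i\mu_j}\Big),$$
where $\mathcal E_0$ satisfies the bounds stated for $\mathcal E$.

For $i\geq2$, the Codazzi equation gives $A_{11;i}=B_{i1;1}+O(1)$. Since $\gamma<1$ and $\mu_1\leq\lambda_1$,
$$(1+\gamma)\frac{A_{11;i}^2}{\mu_i\lambda_1^2}\leq\frac{2B_{i1;1}^2}{\lambda_1\mu_1\mu_i}+\frac C{\mu_i\lambda_1^2}.$$
The last term is absent in constant curvature.

For $i=1$, put $b_k=B_{kk;1}/\mu_k$, so that $\sum b_k=O(1)$. Fix $\gamma<\gamma'<1/(n-1)$. The Cauchy-Schwarz inequality gives $\sum b_k^2\geq(1+\gamma')b_1^2-C$. Since $A_{11;1}=\mu_1b_1+f_{;1}$,
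$$(1+\gamma)\frac{A_{11;1}^2}{\mu_1\lambda_1^2}\leq\frac{\sum b_k^2+C}{\lambda_1}+\frac{Cf_{;1}^2}{\mu_1\lambda_1^2}.$$
Multiplying these inequalities by $E/n$ and adding them proves the lemma. $\square$

Define
$$\psi(f)=\log(1+f)-\frac1{1+f},\qquad Z=\log\lambda_1-\psi(f).$$
For $Z\geq1$ we have $\mu_1\geq e^{Z-1}$. Since $\mu_1\mu_n^{n-1}\leq\phi$, both $E$ and $(1+f)/\lambda_1$ tend uniformly to $0$ as $Z\to\infty$.

**Corollary 6.3.** *There is $Z_0$ such that, weakly on $\{Z\geq Z_0\}$,*
$$\mathcal PZ\leq C-c|\nabla Z|_\omega^2.$$
*If $M$ has constant curvature $1$, then also $\mathcal PZ\leq-1/2$ there.*

**Proof:** We have $f\psi'=1-(1+f)^{-2}$, $\psi'\leq2/(1+f)$ and $-\psi''\geq(1+f)^{-2}$. Thus
$$\mathcal P\psi(f)\geq f\psi'\Big(Q+\sum\omega_iW_{ii}-CE\Big)+\frac{|\nabla f|_\omega^2}{(1+f)^2}.$$
Subtract this from Lemma 6.2. For large $Z$, the gradient terms are at most $-c|\nabla Z|_\omega^2$. By (2.2),
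$$\frac Q{(1+f)^2}-E\lambda_1\leq\frac{f^2}{(1+f)^2}+E\leq f\psi'+E.$$
The remaining terms are therefore at most $\mathcal E+f\psi'(1-\sum\omega_iW_{ii})+CE$. This is bounded above. In curvature $1$, $W=\mathrm{Id}$, and it is at most $-1/2$ for large $Z$. $\square$

**Proof of Proposition 6.1:** The function $Z$ is bounded at $t=0$ and, by Proposition 5.1, along $\partial S$. It therefore suffices to exclude parabolic maxima of suitable test functions at points where $Z$ is large.

(i) Use $Z-C't$ with $C'$ large.

(ii) Use $Z+\alpha\log\zeta$ on $\mathcal C_{h/2}$, where $\zeta=h/2-v$. Since $\zeta$ is strictly convex, Proposition 2.2 gives $\mathcal P\zeta\leq-c$ for large $Z$. At a parabolic maximum we would have
$$0\leq C-(c\alpha^2-\alpha)|\nabla\log\zeta|_\omega^2-c\alpha/\zeta,$$
which fails for large $\alpha$. Now apply Corollary 4.2.

(iii) If $w$ is strictly convex, then $\mathcal Pw\leq-c$ for large $Z$, and we use $Z+\alpha w$ with $\alpha$ large. In curvature $1$, we use $Z$ itself. $\square$

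## 7 - Compactness.

It remains to bound the speed away from the boundary. Here $T$ may be infinite.

**Proposition 7.1.** *If $\lambda_1\leq C_0(1+f)$ on $S\times[0,T)$, then $A$ is bounded on $S\times[0,T)$.*

We use two classical results.

(a) Pointed immersed hypersurfaces with uniformly bounded shape operators, in smoothly converging ambient metrics, subconverge in $C^1$ to a $C^{1,1}$ immersion on intrinsic balls avoiding the boundary (see [14], [18]).

(b) A complete, connected, locally convex hypersurface of $\mathbb R^{n+1}$, $n\geq2$, with a point of strict convexity is embedded as the boundary of a convex body (see [8], [9]).

The next lemma is a $C^{1,1}$ version of a theorem of Hamilton [7], whose argument also rests on quasiconformality of the Gauss map.

**Lemma 7.2.** *Let $\Sigma$ be a complete, connected, non-compact, $C^{1,1}$ immersed hypersurface of $\mathbb R^{n+1}$. If $0\leq\lambda_n\leq\lambda_1\leq C_0\lambda_n$ almost everywhere, then $\Sigma$ is a hyperplane.*

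**Proof:** Otherwise $K>0$ on a set of positive measure, so that $\Sigma$ has a point of strict convexity. By (b), it bounds an unbounded convex body. Its Gauss image thus lies in a closed hemisphere, and $\operatorname{Vol}(\Sigma\cap B_r)\leq Cr^n$.

On this hemisphere, the volume form of the sphere is $d\alpha$ for a bounded form $\alpha$. Moreover, $|N^*\alpha|\leq C\lambda_1^{n-1}\leq CK^{(n-1)/n}$. For compactly supported $\zeta\geq0$, Stokes' theorem gives
$$\int\zeta^nK\leq C\int|\nabla\zeta|\,\zeta^{n-1}K^{(n-1)/n}.$$
By Hölder's inequality, $\int\zeta^nK\leq C\int|\nabla\zeta|^n$. For the logarithmic cut-off between the radii $r$ and $r^2$, the right-hand side is $O((\log r)^{1-n})$. Thus $K=0$ almost everywhere, a contradiction. $\square$

**Proof of Proposition 7.1:** Suppose that $f$ is unbounded. Choose $(q_j,t_j)$ with
$$f_j:=f(q_j,t_j)=\max_{S\times[0,t_j]}f\to\infty.$$
The times $t_j$ are bounded away from $0$. By Corollary 4.2, the distance from $q_j$ to $\partial S$ is bounded below at time $t_j$, and hence at all earlier times.

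Multiply lengths by $f_j$ and set $\tau=f_j^2(t-t_j)$. Use normal coordinates $x$ about $X(q_j,t_j)$ in which $N(q_j,t_j)$ is a fixed vector $\mathbf e$. Fix $R>1$. For $\tau\in[-R^2,0]$, the rescaled quantities satisfy
$$f\leq\min(1,\lambda_n),\qquad\lambda_1\leq C_0(f_j^{-1}+f).$$
Over this interval, points move by at most $R^2$. By (2.1), the induced metrics are equivalent, uniformly in $j$.

For any $\tau_j\in[-R^2,0]$, the hypersurfaces at time $\tau_j$, pointed at $q_j$, subconverge by (a). The limit is complete. It is non-compact, since $S$ is connected and has boundary. The pinching inequalities are linear in the second derivatives of local graph functions, and so pass to the weak limit. By Lemma 7.2, the limit is a hyperplane.

For $\tau_j=0$, this hyperplane is $\mathbf e^\perp$. Every other limit contains $\mathbf e^\perp$ in its $R^2$-neighbourhood, and is therefore parallel to it. Let $D_j$ be the intrinsic ball of radius $4R^2$ about $q_j$ at $\tau=0$. By connectedness, $N\to\mathbf e$ uniformly on $D_j\times[-R^2,0]$. For large $j$, we also have $|x|>R$ on $\partial D_j\times[-R^2,0]$.

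The function $\zeta=1-(|x|^2-\tau)/R^2$ is thus non-positive on the parabolic boundary of this cylinder, and equals $1$ at $(q_j,0)$. Return to the original scale and let $Y$ be the coordinate field in the direction $\mathbf e$. Lemma 4.1 applies with $\rho=R/(2f_j)$, and with $\epsilon$ independent of $R$ and $j$. It gives $f_j\leq Cf_j/R$, with $C$ independent of $R$. For large $R$ this is impossible. $\square$

**Corollary 7.3.** *$T=\infty$, and all derivatives of $u$ are uniformly bounded on $\mathcal C_{h/8}$. Under either hypothesis of Theorem 1.1, $A$ and all its derivatives are uniformly bounded on $S$.*

**Proof:** Where $A$ is bounded, so are $f$ and the $\mu_i^{\pm1}$. In graph charts of uniform size, the flow is then a uniformly parabolic equation $u_t=\mathcal F(x,u,Du,D^2u)$, with $\mathcal F$ smooth and concave in $D^2u$, and with $u_t$ and $D^2u$ bounded. For such equations, Krylov's theorem gives $C^{2+\alpha,1+\alpha/2}$ bounds on smaller cylinders, including up to a flat boundary on which $u=0$ (see [11], [15]). Schauder estimates give the higher derivatives. The assertions now follow from Propositions 6.1 and 7.1. $\square$

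## 8 - Convergence and Existence.

Let $H=\operatorname{Tr}A$, so that $H\geq n\phi^{1/n}\geq c$. By (2.1), the volume decreases at the rate $\int fH$. Therefore
$$c\int_0^\infty\!\!\int_Sf\leq\int_0^\infty\!\!\int_SfH<\infty.\tag{8.1}$$

**Proof of Theorem 1.1:** The function $f\geq0$ vanishes on $\partial S$. By Proposition 2.2 and Corollary 7.3, it solves a uniformly parabolic, homogeneous, linear equation with uniformly smooth coefficients. The local maximum principle and Schauder estimates give, for $t\geq1$,
$$\|f(\cdot,t)\|_{C^k}\leq C_k\int_{t-1}^t\!\int_Sf.$$
By (8.1), the right-hand side is integrable in $t$. It follows from (2.1) that the induced metrics stay uniformly equivalent, and that $X(\cdot,t)$ converges smoothly to an immersion with $f=0$. This is a solution. The deformation is that of Lemma 2.1, followed by the flow. $\square$

We also record the smooth case of Theorem 1.2.

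**Lemma 8.1.** *In the setting of Theorem 1.2, let $\hat u\geq0$ be smooth and vanish on $\partial\Sigma_0$, with LSC graph satisfying $K\geq k$. Then some solution is the graph of a smooth $u$ with $0\leq u\leq\hat u$.*

**Proof:** Take $\phi=k$, and work in the local coordinates $(p,z)\mapsto\exp(zN_0(p))$. The operator $f$ is elliptic on all graphs, and $f[\hat u]\geq0\geq f[0]$. If $\hat u\equiv0$, it is a solution. Otherwise, the strong maximum principle and Hopf's lemma show that $\hat u$ is positive in the interior, with positive inward derivative. We may thus start the flow from a graph lying between $0$ and $\hat u$.

While the flow is a graph, comparison gives $0\leq u\leq\hat u$. Hence $\sigma=\langle\partial_z,N\rangle\geq c$ along the boundary. If the graph property first failed at some time in $(0,\infty]$, then $\sigma\geq0$ would have an interior zero at that time. At this zero, $\partial_z$ is tangent to the hypersurface. Since $\partial_z$ is geodesic, the derivative of $\sigma$ along it is $A(\partial_z,\partial_z)>0$, which is impossible. $\square$

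## 9 - Surfaces.

Let $n=2$, and let $M$ be any complete manifold. Following Labourie [12], we take limits of the Gauss lifts $(X,N):S\to UM$ in the unit tangent bundle. The last step below is a form of his dichotomy between immersed and everywhere degenerate limits.

**Proof of Theorem 1.3:** *Step 1: area bounds.* We have $0\leq K-\phi=f(\mu_1+\mu_2+f)\leq fH$. By (8.1), there are times $t_j\to\infty$ at which
$$\int_S(K-\phi)\to0.\tag{9.1}$$
Since $f\geq0$ vanishes on $\partial S$, the integral of $\operatorname{Tr}\nabla^2f$ is non-positive. By (2.1),
$$\frac d{dt}\int_SH\leq\int_Sf\,(\operatorname{Tr}A^2-H^2+\operatorname{Tr}W)\leq C\int_Sf.$$
Thus $\int H$ is bounded. The metric induced by the lift is $\tilde g=g+\langle A\cdot,A\cdot\rangle$. Its area is at most $\int(1+H+K)$, which is bounded at the times $t_j$.

*Step 2: local limits.* Fix a point of $UM$. Take normal coordinates $(x,z)\in\mathbb R^2\times\mathbb R$ in which it is the vector $-\partial_z$ at the origin. Parametrise nearby unit vectors by $(x,z,p)$, as normals to the planes $dz=p\cdot dx$.

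The second fundamental form of a graph $z=u(x)$ is a positive multiple of $D^2u+\mathcal A$, and
$$K/\phi=\det(D^2u+\mathcal A)/\Psi.$$
Here $\mathcal A$ and $\Psi$ are smooth functions of $(x,z,p)$. At the centre, $\mathcal A=0$ and $\Psi=\kappa^2$, where $\kappa=\phi(0)^{1/2}$.

Put $J=\kappa\,\mathrm{Id}-\mathcal A$, and make the Legendre-Lewy transformation
$$\eta=p+\kappa x,\qquad U=x\cdot\eta-\tfrac\kappa2|x|^2-z.$$
On the lift of an LSC surface, $\partial\eta/\partial x=D^2u+\kappa\,\mathrm{Id}>J>0$ near the centre. Thus $\eta$ is a local coordinate. Since $dU=x\cdot d\eta$, we have
$$x=DU,\qquad0<D^2U<J^{-1}.$$
In particular, $(x,z,p)$ is a smooth function of $(\eta,U,DU)$, and $\tilde g$ is uniformly equivalent to $|d\eta|^2$. Away from the boundary, the lifts are therefore represented over $\eta$-discs of uniform size by functions $U$ bounded in $C^{1,1}$.

Since $D^2u+\mathcal A=(D^2U)^{-1}-J$, these functions satisfy
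$$1-\operatorname{Tr}(JD^2U)+(\det J-\Psi)\det D^2U=\Psi\,(K/\phi-1)\det D^2U.$$
By (9.1), the right-hand side tends to $0$ in $L^1(d\eta)$. Hessian determinants are weakly continuous on bounded subsets of $C^{1,1}$. Every limit $U$ therefore satisfies, almost everywhere,
$$\operatorname{Tr}(JD^2U)-(\det J-\Psi)\det D^2U=1,\qquad0\leq D^2U\leq J^{-1}.\tag{9.2}$$

In a small enough chart, $J-\kappa\,\mathrm{Id}$ and $\det J-\Psi$ are as small as we wish. Difference quotients of $U$ then satisfy linear equations with bounded right-hand sides and with coefficients uniformly close to $\kappa\delta^{ij}$. The Calderón-Zygmund estimate gives $U\in W^{3,3}_{\mathrm{loc}}\subseteq C^{2,1/3}_{\mathrm{loc}}$. By Schauder theory, $U$ is smooth (see [3]).

*Step 3: the global limit.* For small fixed $\epsilon>0$, consider the parallel surfaces $\exp(\epsilon N)$. Since $A>0$, the Jacobi equation shows that their shape operators are uniformly bounded and their metrics are uniformly equivalent to $\tilde g$. Their areas are bounded by Step 1. Near the boundary they converge smoothly, by Corollary 7.3 and the monotonicity of $u$.

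By result (a) of Section 7, they subconverge in $C^1$, after reparametrisations of $S$ fixing $\partial S$. The Gauss lifts of the original surfaces therefore converge uniformly. By Step 2, the limit is, after reparametrisation, a smooth immersion $S\to UM$. Let $X_\infty$ be its projection to $M$.

*Step 4: non-degeneracy.* Let $O$ be the open set on which $X_\infty$ is an immersion. It contains a neighbourhood of $\partial S$, and in the above charts it is $\{D^2U>0\}$. By (9.2), $X_\infty$ is LSC with $K=\phi$ on $O$, and is thus a stationary solution of the flow there. Since $f=0$, we have $Q=\phi\leq E\lambda_1$. Lemma 6.2, with $\gamma=2/3$, gives
$$\Delta\theta\leq C\theta,\qquad\theta:=\lambda_1^{-2/3}.$$
Where $\lambda_1$ is large, it is simple, and this inequality holds classically.

The numbers $\omega_i(1+\lambda_i^2)$ lie between $\min(1,\phi)$ and $\max(1,\phi)$. Thus $\Delta$ is uniformly elliptic in the coordinate $\eta$. Its first order coefficients $\Delta\eta^k$ are bounded, by Proposition 2.2 and the chain rule, because $\eta$ is a smooth function of $(X,N)$ and $Q$ is bounded.

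Suppose that $O\neq S$. Choose a small $\eta$-disc in $O$ whose closure meets $S\setminus O$ at a single point $\eta_0$. Near $\eta_0$, $1/\lambda_1$ is comparable to the least eigenvalue of $D^2U$. If $\xi$ is a unit null vector of $D^2U(\eta_0)$, then $D^2U(\xi,\xi)$ is smooth, non-negative and zero at $\eta_0$. It is therefore $O(|\eta-\eta_0|^2)$, so that
$$0<\theta\leq C|\eta-\eta_0|^{4/3}$$
in the disc. This contradicts Hopf's lemma. Hence $O=S$, and $X_\infty$ is a solution. $\square$

## 10 - Non-Existence in Higher Dimensions.

Let $n\geq3$. Our example is suggested by Pogorelov's solutions with singularities along a line [16]. A related obstruction in flat spacetimes appears in [1].

Parametrise the hyperboloid $\mathbb H^{n+1}$ by
$$\big(x,\ \sqrt{1+|x|^2}\sinh\tau,\ \sqrt{1+|x|^2}\cosh\tau\big),\qquad x\in\mathbb R^n.$$
Let $(M_0,g_0)$ be its quotient by $\tau\mapsto\tau+4$. For any function $G$ of $x$ alone,
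$$\operatorname{Hess}G=D^2G(dx,dx)+(x\cdot DG)\,g_0,\qquad|\nabla G|^2=|DG|^2+(x\cdot DG)^2.\tag{10.1}$$
Write $x=(x',x_n)$, $s=|x'|$ and $\rho=x_n/\sqrt{1+s^2}$. Then $g_0=g_B+(1+s^2)g_F$, where $g_B$ is the hyperbolic metric in the variable $x'$, and
$$g_F=\frac{d\rho^2}{1+\rho^2}+(1+\rho^2)\,d\tau^2.$$
Define
$$\hat\Sigma=\{|x|^2=5,\ x_n\leq2\},\qquad\Gamma=\partial\hat\Sigma=\{s=1,\ x_n=2\}\cong S^{n-2}\times S^1.$$
This is part of a tube about the closed geodesic $\{x=0\}$. It is LSC with $K=(6/5)^{(n-2)/2}>1$.

Let $M=M_0\setminus\{s=0,\ \rho\geq1\}$, with the metric
$$g_0+\chi_1(s)\chi_2(\rho)\,\frac{|dx'|^2+d\vartheta^2}{s^2+\vartheta^2}.$$
Here $\vartheta(\rho)\geq0$ is smooth and vanishes exactly for $\rho\geq1$. The cut-off $\chi_1\geq0$ equals $1$ near $0$ and is supported in $\{s<1/10\}$. The cut-off $\chi_2\geq0$ equals $1$ on $\{\rho\geq3/4\}$ and is supported in $\{\rho>1/2\}$.

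The metric is complete, since it dominates $g_0$ and $\log(s^2+\vartheta^2)$ is Lipschitz near the deleted set. It equals $g_0$ outside $V=\{s<1/10,\ \rho>1/2\}$, and thus near $\hat\Sigma$. On $\{\rho>1\}$ it is still a warped product with fibre metric $g_F$.

Let $X:S\to M$ be any compact LSC immersion mapping $\partial S$ diffeomorphically onto $\Gamma$. Here $S$ need not be connected. Let $\nu$ be its inward conormal.

**Lemma 10.1.** *There is $k_0>0$, independent of $X$, such that $K<k_0$ implies $x_n>0$ on $X(S)$.*

**Proof:** Let $G=s+s^{3/2}-x_n$. It vanishes on $\Gamma$ and is negative on $\overline V$. Since $dx'$ has rank $n-1\geq2$, it does not vanish on any tangent hyperplane. Through any interior point with $s=0$, there is thus a smooth curve in $S$ along which $s\geq c|t|$. Such a point cannot be a local maximum of $G\circ X$.

Suppose that $G\circ X$ has a positive maximum. There $s>0$ and
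$$m:=x\cdot DG=G+\tfrac12s^{3/2}>\tfrac12s^{3/2}.$$
By (10.1), $\operatorname{Hess}G\geq mg_0>0$, and maximality gives $A\geq\operatorname{Hess}G/|\nabla G|$.

If $m\geq1$, then $|\nabla G|\leq Cm$, so that $K\geq c$. If $m\leq1$, then $x$ and $|\nabla G|$ are bounded. The tangent space splits orthogonally into $n-2$ angular directions, a meridian direction and $\partial_\tau$. The form $\operatorname{Hess}G$ is diagonal in this splitting, and is at least $cs^{-1}$, $cs^{-1/2}$ and $cs^{3/2}$ on the three factors. Hence $K\geq cs^{3-n}\geq c'$.

For small $k_0$, we therefore have $G\leq0$, that is, $x_n\geq s+s^{3/2}$. A point with $x_n=0$ would be an interior maximum with $s=0$, which we have excluded. $\square$

**Lemma 10.2.** *Let $L$ be a submersion from an open subset of $M$ into $\mathbb R$, with totally geodesic level sets, and let $P=\{L\geq0\}$. Suppose that $X^{-1}(P)$ is compact, that $\Gamma_0=\Gamma\cap P$ is connected, and that $L=0$ and $dL(\nu)>0$ on $\Gamma_0$. Then $\Gamma_0$ is null-homotopic in $P$.*

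**Proof:** At a critical point, the Hessian of $L\circ X$ is $\pm|\nabla L|A$. All critical points are thus non-degenerate maxima or minima. Upward gradient lines starting on $\Gamma_0$ enter the interior, stay in $X^{-1}(P)$ and never return to $\partial S$. Each converges to a local maximum. The basins of these maxima are open and $\Gamma_0$ is connected, so the limit is the same for every line. The flow therefore carries the compact set $\Gamma_0$ into a small ball. $\square$

**Proof of Theorem 1.4:** Suppose that $K<k_0$. Along $\Gamma$, write $N=\alpha\nabla(s/x_n)+\beta\nabla\rho$. On $T\Gamma$,
$$A=\alpha\operatorname{Hess}(s/x_n)+\beta\operatorname{Hess}\rho.$$
By (10.1), the first Hessian is positive along $S^{n-2}$ and zero along $S^1$, and the reverse holds for the second. Thus $\alpha,\beta>0$. Since $\nu\perp N$, the numbers $d(s/x_n)(\nu)$ and $d\rho(\nu)$ are non-zero and of opposite signs. These signs are constant, since $\Gamma$ is connected.

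If $d(s/x_n)(\nu)>0$, take $L=x_1/x_n-1/2$ on $\{x_n>0\}\setminus\overline V$. We have $|x_1/x_n|\leq1/5$ on $\overline V$, so Lemma 10.1 shows that $X^{-1}(P)$ is compact. The set $\Gamma_0$ is a circle along which $\tau$ winds once. It is not null-homotopic, contradicting Lemma 10.2.

If $d\rho(\nu)>0$, take
$$L=\frac\rho{\sqrt{1+\rho^2}\cosh\tau}-\sqrt{2/3}\qquad\text{on }\{\rho>1,\ |\tau|<2\}.$$
Its level sets are products of $\mathbb R^{n-1}\setminus\{0\}$ with geodesics of $g_F$, and are thus totally geodesic. The set $P$ lies in $\{\rho\geq\sqrt2,\ |\tau|\leq1\}$ and is closed in $M$. Now $\Gamma_0=S^{n-2}\times\{0\}$. Since $x'$ maps $P$ into $\mathbb R^{n-1}\setminus\{0\}$, this sphere is not null-homotopic in $P$. This again contradicts Lemma 10.2. $\square$

*Remark:* The two cases correspond to the two orientations of $\Gamma$, and $\hat\Sigma$ belongs to the first. That case does not use the modification of $M_0$. For oriented boundaries, the conjecture therefore already fails in the complete hyperbolic manifold $M_0$.

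## A - Weak Barriers.

We use the setting of Theorem 1.2, with the coordinates of Lemma 8.1. As in (3.1), the second fundamental form of the graph of $u$ is a positive multiple of
$$\mathsf h[u](\xi,\xi)=-D^2u(\xi,\xi)+(\operatorname{Hess}z-u_k\operatorname{Hess}x^k)(\hat\xi,\hat\xi).$$
Call a function **strict** at a point when its graph is LSC with $K>k$ there.

At interior points, the functions $\varphi$ touching $\hat u$ from above have bounded gradients and satisfy $\mathsf h[\varphi]\geq c$. This has two consequences. First, $D^2\varphi\leq C$, so that $\hat u$ is semiconcave. Second, for small $\delta>0$, independent of the point, $\varphi+\delta'$ is strict at the point of contact for all $\delta'\in[0,\delta]$.

Call a smooth function on $\Sigma_0$ **admissible** when it is strict wherever it is at most $\hat u+\delta$. We patch such functions together by Richberg's method. Let $\chi$ be smooth, with $\chi(t)=\max(t,0)$ for $|t|\geq1$ and $\chi''>0$ on $(-1,1)$.

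**Lemma A.1.** *If $u_1$ and $u_2$ are admissible, then so is the regularised minimum $u_\eta=u_1-\eta\chi((u_1-u_2)/\eta)$, for small $\eta>0$.*

**Proof:** With $\theta=\chi'$, we have $Du_\eta=(1-\theta)Du_1+\theta Du_2$ and
$$-D^2u_\eta=-(1-\theta)D^2u_1-\theta D^2u_2+\eta^{-1}\chi''\,D(u_1-u_2)^{\otimes2}.$$
Suppose that admissibility fails at points converging to $x$ as $\eta\to0$, with $\theta\to\theta_0$. Necessarily $u_1(x)=u_2(x)\leq\hat u(x)+\delta$, so both functions are strict at $x$.

If $\theta_0\in\{0,1\}$ or $Du_1(x)=Du_2(x)$, then continuity and the concavity of $\det^{1/n}$ give a contradiction. Otherwise, the last term blows up. On the kernel of $D(u_1-u_2)$, the vector $\hat\xi$ does not depend on $\theta$, so $\mathsf h[u_\eta]$ converges there to $(1-\theta_0)\mathsf h[u_1]+\theta_0\mathsf h[u_2]>0$. The graph is then LSC with $K\to\infty$, again a contradiction. $\square$

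**Lemma A.2.** *For small $\delta$, there is an admissible function $b$ which vanishes on $\partial\Sigma_0$ and exceeds $\hat u$ in the interior.*

**Proof:** Let $d$ be the distance to $\partial\Sigma_0$, and let $\mathrm{II}=-\nabla^2d$ on $T\partial\Sigma_0$. For a function vanishing on the boundary with inward slope $\Lambda$, the tangential part of $\mathsf h$ is $A_0+\Lambda\,\mathrm{II}$.

Let $\sigma(y)$ be the inward slope of $\hat u$. By semiconcavity, $\hat u\leq\sigma d+Cd^2$. The function touching $\hat u$ at $y$ has a slope $\Lambda_y\geq\sigma(y)$, and $A_0+\Lambda_y\mathrm{II}\geq\epsilon(1+\Lambda_y^2)^{1/2}$. Since $A_0\geq0$, there is $c>0$, independent of $y$, such that
$$A_0+\Lambda\,\mathrm{II}\geq\epsilon\min(\Lambda,1/2)\qquad\text{for }0\leq\Lambda\leq\sigma(y)+c.$$
By continuity, $\sigma$ may be replaced here by its upper semicontinuous envelope $\bar\sigma$.

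Near $y$, the constant $\Lambda=\bar\sigma(y)+c$ therefore satisfies $\Lambda>\sigma+c/2$ and $A_0+\Lambda\,\mathrm{II}>0$. Both conditions are convex in $\Lambda$, so a partition of unity gives a smooth $\Lambda$ satisfying them everywhere. For large $\Lambda'$, the function $b=\Lambda d-\Lambda'd^2$ is strict near the boundary and exceeds $\hat u$ for small $d>0$. Extend it so as to exceed $\hat u$ throughout the interior. As $\delta\to0$, the set $\{b\leq\hat u+\delta\}$ shrinks to the boundary, so $b$ is admissible. $\square$

**Proof of Theorem 1.2:** Let $\varphi$ touch $\hat u$ at an interior point $P$. For $0<\eta'\ll\eta\ll1$, consider $\varphi+\delta+\eta|x-P|^2-\eta'$ on a small ball about $P$. It extends to an admissible function which exceeds $\hat u$ everywhere and is less than $\hat u+\delta$ at $P$.

By compactness, the minimum of $b$ and finitely many such functions is everywhere less than $\hat u+\delta$. By Lemma A.1, their iterated regularised minimum is strict everywhere. It is non-negative and equals $b$ near the boundary. Lemma 8.1 now gives a solution $u$, vanishing on the boundary, with $0\leq u<\hat u+\delta$.

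If $u-\hat u$ had a positive maximum $\delta'$, then some function $\varphi+\delta'$ would touch $u$ from above at an interior point. Since this function is strict there, the graph of $u$ would have $K>k$. Hence $u\leq\hat u$. $\square$

## B - Bibliography.

[1] Bonsante F., Fillastre F., The equivariant Minkowski problem in Minkowski space, *Ann. Inst. Fourier* **67** (2017).

[2] Caffarelli L., Nirenberg L., Spruck J., The Dirichlet problem for nonlinear second-order elliptic equations I, *Comm. Pure Appl. Math.* **37** (1984), 369–402.

[3] Gilbarg D., Trudinger N. S., *Elliptic Partial Differential Equations of Second Order*, Springer (2001).

[4] Greene R. E., Wu H., $C^\infty$ convex functions and manifolds of positive curvature, *Acta Math.* **137** (1976), 209–245.

[5] Guan B., The Dirichlet problem for Monge-Ampère equations in non-convex domains and spacelike hypersurfaces of constant Gauss curvature, *Trans. Amer. Math. Soc.* **350** (1998), 4955–4971.

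[6] Guan B., Spruck J., The existence of hypersurfaces of constant Gauss curvature with prescribed boundary, *J. Differential Geom.* **62** (2002), 259–287.

[7] Hamilton R. S., Convex hypersurfaces with pinched second fundamental form, *Comm. Anal. Geom.* **2** (1994), 167–172.

[8] van Heijenoort J., On locally convex manifolds, *Comm. Pure Appl. Math.* **5** (1952), 223–242.

[9] Jonker L. B., Norman R. D., Locally convex hypersurfaces, *Canad. J. Math.* **25** (1973), 531–538.

[10] Krylov N. V., Sequences of convex functions and estimates of the maximum of the solution of a parabolic equation, *Siberian Math. J.* **17** (1976), 226–236.

[11] Krylov N. V., *Nonlinear Elliptic and Parabolic Equations of the Second Order*, Reidel (1987).

[12] Labourie F., Problèmes de Monge-Ampère, courbes holomorphes et laminations, *Geom. Funct. Anal.* **7** (1997), 496–534.

[13] Labourie F., Un lemme de Morse pour les surfaces convexes, *Invent. Math.* **141** (2000), 239–297.

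[14] Langer J., A compactness theorem for surfaces with $L_p$-bounded second fundamental form, *Math. Ann.* **270** (1985), 223–234.

[15] Lieberman G. M., *Second Order Parabolic Differential Equations*, World Scientific (1996).

[16] Pogorelov A. V., *The Minkowski Multidimensional Problem*, Winston (1978).

[17] Schnürer O. C., Smoczyk K., Neumann and second boundary value problems for Hessian and Gauß curvature flows, *Ann. Inst. H. Poincaré Anal. Non Linéaire* **20** (2003).

[18] Smith G., An Arzela-Ascoli theorem for immersed submanifolds, *Ann. Fac. Sci. Toulouse Math.* **16** (2007), 817–866.

[19] Smith G., Compactness results for immersions of prescribed Gaussian curvature I - analytic aspects, arXiv:0912.0248.

[20] Smith G., Compactness for immersions of prescribed Gaussian curvature II - geometric aspects, arXiv:1002.2982.

[21] Smith G., The non-linear Plateau problem in non-positively curved manifolds, arXiv:1004.0374.

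[22] Smith G., The Plateau problem for convex curvature functions, arXiv:1008.3545.

[23] Spruck J., Fully nonlinear elliptic equations and applications to geometry, *Proceedings of the ICM (Zürich, 1994)*, Birkhäuser (1995), 1145–1152.

[24] Trudinger N. S., On the Dirichlet problem for Hessian equations, *Acta Math.* **175** (1995), 151–164.

[25] Trudinger N. S., Wang X.-J., On locally convex hypersurfaces with boundary, *J. Reine Angew. Math.* **551** (2002), 11–32.

[26] Tso K., Deforming a hypersurface by its Gauss-Kronecker curvature, *Comm. Pure Appl. Math.* **38** (1985), 867–882.
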